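\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
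\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tr}{tr}

\title[Hyperbolic 3-manifolds generate the Bloch group]{Hyperbolic 3-manifolds generate the Bloch group of the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Bloch group of $\Qb$ is generated by the Bloch invariants of closed hyperbolic $3$-manifolds. As a consequence we prove the conjecture of Garoufalidis, Thurston and Zickert that the volume of any boundary-unipotent representation of a $3$-manifold group is an integral linear combination of volumes of hyperbolic $3$-manifolds. For non-real number fields that are stable under complex conjugation, we also prove Neumann's conjecture with control of the trace field, after inverting $2$.
\end{abstract}
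\maketitle

\section{Introduction}
Boundary-unipotent representations of a $3$-manifold group can be computed from a triangulation by means of Ptolemy coordinates. These come from the work of Fock and Goncharov~\cite{FG}. They were introduced for $\SL(n,\C)$ by Garoufalidis, Thurston and Zickert~\cite{GTZ} and for the simple groups of rank two by Zickert~\cite{Zi}; the cluster structures for general groups are due to Goncharov and Shen~\cite{GS}. The Ptolemy coordinates of an $\SL(n,\C)$-representation give an element of the Bloch group, and hence a volume. Many of the volumes computed in~\cite{GTZ} agree numerically with integral combinations of volumes of hyperbolic $3$-manifolds, and it is conjectured there that every such volume is of this form. This would follow from a conjecture of Neumann (see~\cite{Ne} and \cite[Sec.~1.2]{GTZ}) that hyperbolic $3$-manifolds generate the Bloch group.

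Our main result is that closed hyperbolic $3$-manifolds generate the Bloch group of $\Qb$. This is the largest group they can generate, and it is enough to prove the conjecture on volumes. When a number field has just one complex place, its Bloch group has rank one and an arithmetic manifold gives an element of infinite order. Apart from constructions based on arithmetic manifolds, the earlier evidence that we know of is experimental~\cite{CGHN,GTZ}.

The proof first represents a homology class by two convex cocompact manifolds with isometric ends, and then closes up both in the same way. Several ideas are borrowed. Closing up an end by reflections in circles is due to Brooks~\cite{Br}, who has to deform the group first; we cannot deform, since the two manifolds must keep the same ends. Neumann~\cite[Sec.~3]{Ne} proposed looking for hyperbolic manifolds inside arithmetic quotients of products of hyperbolic spaces. We find free groups there by a method of Bowen~\cite{Bo}. Building a closed object from a positive solution of linear gluing equations is familiar from Kahn and Markovi\'c~\cite{KM} and Agol~\cite{Ag}.

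\section{Statement of results}
The homology of a group means its integral homology as a discrete group. Manifolds are oriented and may be disconnected. For a subring $A$ of $\C$ we put $\PSL(2,A)=\SL(2,A)/\langle -I\rangle$. A hyperbolic manifold is \emph{defined over} a field $F$ if its holonomy lies in $\PGL(2,F)$. Its invariant trace field is then contained in $F$.

\subsection{The Bloch group}
A closed $3$-manifold with a flat $\PSL(2,\C)$-bundle determines a class in $H_3(\PSL(2,\C))$. For a closed hyperbolic manifold $M$ we denote this class by $[M]$. The Bloch group $\B(\C)$ is the quotient of $H_3(\PSL(2,\C))$ by its torsion subgroup, and the Bloch invariant $\beta(M)$ is the image of $[M]$. We refer to~\cite{Ne} for background.

\begin{theorem}\label{thm:main}
Every class in the image of $H_3(\PSL(2,\Qb))\to H_3(\PSL(2,\C))$ equals $[M^+]-[M^-]$ for closed hyperbolic $3$-manifolds $M^+$ and $M^-$. In particular, the Bloch invariants of closed hyperbolic $3$-manifolds generate $\B(\Qb)$.
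\end{theorem}

By Mostow rigidity every class $[M]$ lies in this image. Hence Neumann's conjecture for $\B(\C)$ is now equivalent to the rigidity conjecture $\B(\C)=\B(\Qb)$.

\subsection{Volumes of representations}
The following is the conjecture of~\cite[Sec.~1.2]{GTZ}. Here $p\SL(n,\C)=\SL(n,\C)/\langle\pm I\rangle$ for even $n$, and $\Vol_\C$ is the complex volume.

\begin{theorem}\label{thm:volume}
Let $\rho$ be a boundary-unipotent representation of the fundamental group of a compact $3$-manifold in $\SL(n,\C)$ or $p\SL(n,\C)$. There are closed hyperbolic $3$-manifolds $M^+$ and $M^-$ with
\begin{equation}
\Vol_\C(\rho)=\Vol_\C(M^+)-\Vol_\C(M^-)\in\C/i\pi^2\Q.
\end{equation}
In particular, $\Vol(\rho)=\Vol(M^+)-\Vol(M^-)$.
\end{theorem}

\begin{remark}
This covers the representations in $\Sp(4,\C)/\langle-I\rangle$ computed in~\cite{Zi}. For any other simple group one can compose with the adjoint representation. The resulting factor (a Dynkin index) does not matter: $\B(\Qb)$ is divisible, so by Theorem~\ref{thm:main} the integral combinations of volumes of closed hyperbolic $3$-manifolds form a $\Q$-vector space.
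\end{remark}

\subsection{Number fields}
The strong form of Neumann's conjecture says that for a non-real number field $F\subset\C$, the group $\B(F)$ is generated modulo torsion by hyperbolic manifolds with invariant trace field in $F$. Call $F$ \emph{stable} if it is non-real and preserved by complex conjugation. For example, every non-real Galois extension of $\Q$ is stable.

\begin{theorem}\label{thm:field}
Let $F$ be a stable number field and $\beta\in\B(F)$. There are an integer $j\geq0$ and closed hyperbolic $3$-manifolds $M^\pm$ defined over $F$ such that $2^j\beta=\beta(M^+)-\beta(M^-)$ in $\B(\C)$.
\end{theorem}

\begin{remark}
The kernel of $\B(F)\to\B(\C)$ is torsion, so this is the strong conjecture for stable fields with $2$ inverted. We do not prove it at the prime $2$, or for fields that are not stable. Stability is used to define reflections over $F$.
\end{remark}

\subsection{Two constructions}
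Let $N$ be a non-elementary convex cocompact hyperbolic $3$-manifold. Its \emph{body} is the closed $1$-neighborhood of its convex core. Its \emph{ends} are the closures of the components of the complement of the body. If two such manifolds $N^+$ and $N^-$ have isometric ends, we can reverse the orientation of $N^-$ and glue the two bodies along their boundaries. The result is a closed manifold $N^+\cup-N^-$ with a flat bundle. The theorems follow from the next two propositions, in which $F$ is a stable number field.

\begin{proposition}\label{prop:realize}
For every $\xi\in H_3(\SL(2,F))$ there are non-elementary convex cocompact manifolds $N^\pm$ defined over $F$, with isometric quasi-Fuchsian ends, such that $N^+\cup-N^-$ represents the image of $2\xi$ in $H_3(\PSL(2,\C))$.
\end{proposition}

\begin{proposition}\label{prop:close}
Let $\Lambda_0\subset\PSL(2,F)$ be torsion free, non-elementary and convex cocompact. Then the body of $\Hy/\Lambda_0$ embeds isometrically in a closed hyperbolic manifold defined over $F$.
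\end{proposition}

Proposition~\ref{prop:close} is proved by counting. In Section~\ref{sec:subdivide} we enlarge any given manifold so that its ends come from a fixed finite list, and so that they form a linear combination of the ends of certain reflection manifolds $N_\Pi$. In Section~\ref{sec:small} we construct manifolds that have few ends but contain many copies of a given $N_\Pi$. Removing some of these copies creates boundary components facing the opposite way, and there are enough of them to close up all ends.

\section{Arithmetic preliminaries}\label{sec:prelim}
Fix a stable number field $F$ and a finitely generated subgroup $\Lambda_0$ of $\PSL(2,F)$. Let $K=F\cap\R$ and $G=\PSL(2,\C)$. We use the upper half-space model with base point $o=(0,1)$, and write $X^t$ for the closed $t$-neighborhood of a set $X\subset\Hy$.

\subsection{Standard discs}
The elements of $F$ of absolute value $1$ are dense in the unit circle and generate the field $F$. Fix a finite set $E=E^{-1}$ of them which generates $F$ and contains an element $\iota$ of infinite order with argument between $89^\circ$ and $91^\circ$. Choose an even integer $n_0$ such that $\Z[1/n_0][E]=\OO_F[1/n_0]$ and this ring contains the entries of $\Lambda_0$.

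By Chebotarev's theorem, applied to complex conjugation, infinitely many primes $p$ lie below a place of $K$ that has completion $\Q_p$ and is inert in $F$. A rational number of odd valuation at such a prime is not a norm from $F$ to $K$. Take three such primes $p_1,p_2,p_3$ not dividing $n_0$. Choose $d\in\Z[1/2]$ with $0.9<d<1$, congruent to $1$ modulo each odd prime factor of $n_0$, and with $v_{p_1}(d)=v_{p_2}(1-d)=v_{p_3}(16-d)=1$. Then none of the numbers
\begin{equation}
d_1=d,\qquad d_2=1-d,\qquad d_3=(16-d)(16-9d)/256
\end{equation}
is a norm.

For an integer $c\geq1$ let $\lambda_c=c^2-d$. If an odd prime $q$ divides $n_0d_1d_2d_3$, then $d$ is a square modulo $q$, so $q$ divides some, but not all, of the $\lambda_c$. We can therefore fix a finite set $I\ni1$ of positive integers such that $n_0,d_1,d_2,d_3$ are units in the ring $\Z[1/n]$ generated by $1/2$ and the ratios $\lambda_c/\lambda_{c'}$ with $c,c'\in I$. Since $\lambda_1=d_2$, these $\lambda_c$ are units as well. Let $\Theta$ consist of $E$ and these ratios, and put
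\begin{equation}
R=\Z[1/2][\Theta]=\OO_F[1/n],\qquad \Gamma=\PSL(2,R).
\end{equation}
The group $\Gamma$ contains $\Lambda_0$ and is dense in $G$. It is normal in the group $\widehat\Gamma$ generated by $\PGL(2,R)$ and complex conjugation.

\begin{definition}
A \emph{standard disc} is an image under $\PGL(2,R)$ of one of the discs $|z|^2\leq d_j$. A \emph{vertex disc} is an image under $\Gamma$ of $D_0=\{|z|^2\leq d\}$.
\end{definition}

\begin{lemma}\label{lem:discs}
\begin{enumerate}
\item The boundary of a standard disc contains no point of $\PP(F)$.
\item The reflections in standard discs lie in $\widehat\Gamma$, and their images in $\widehat\Gamma/\Gamma$ commute.
\item The pairs of fixed points of hyperbolic elements of $\Gamma$ preserving $D_0$ are dense in $\partial D_0\times\partial D_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement holds because the $d_j$ are not norms. The reflection $z\mapsto d_j/\bar z$ lies in $\widehat\Gamma$, and a product of two reflections lies in $\PGL(2,R)$, so its square lies in $\Gamma$. This gives the second. The stabilizer of $D_0$ is an $S$-arithmetic subgroup of a $K$-form of $\mathrm{SU}(1,1)$. Its image in $\PSL(2,\R)$ is therefore a lattice or dense, which gives the third.
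\end{proof}

\subsection{Depth}
Let $F'$ be the product of the completions of $F$ at the places dividing $n$ and at the infinite places other than the given one. Then $R$ is discrete in $\C\times F'$, and $\Gamma$ is a lattice in $G\times H$, where $H=\SL(2,F')/\langle-I\rangle$. Let $Y$ be the product of the symmetric spaces and trees of the factors of $F'$, with a base point $y_0$. It is a CAT(0) space, and $\widehat\Gamma$ acts properly on $\Hy\times Y$.

A point $(x,y)\in\Hy\times Y$ defines a norm of determinant one on $F_w^2$ at each of these places $w$. At all other places we use the standard norm. For a line $\zeta\in\PP(F)$ let $h_\zeta(x,y)$ be the logarithm of the product of the normalized lengths of a vector spanning $\zeta$. We use the following standard facts of reduction theory (see~\cite{PR}).
\begin{itemize}
\item The functions $h_\zeta$ are permuted by $\widehat\Gamma$ and are uniformly Lipschitz. Each is a Busemann function of $x$ centered at $\zeta$ plus a function of $y$.
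\item By Hadamard's inequality and the product formula,
\begin{equation}\label{eq:had}
h_\zeta+h_{\zeta'}\geq0\qquad\text{for }\zeta\neq\zeta'.
\end{equation}
\item Define the \emph{depth} of $(x,y)$ as $\max(0,-\min_\zeta h_\zeta(x,y))$. For each $L$, the set of points of depth at most $L$ is compact modulo $\Gamma$.
\end{itemize}
By~\eqref{eq:had} a positive depth is attained at a unique $\zeta$. Fix a place above $2$. An \emph{escape ray} from $y$ for $\zeta$ is a path $y(t)$, $t\geq0$, that moves directly away from $\zeta$ in the tree of this place, with $h_\zeta(x,y(t))=h_\zeta(x,y)+t$.

\begin{lemma}\label{lem:frame}
Given $L$ and $\eta>0$ there is a compact set $Y_\eta\subset Y$ with the following property. If $g\in G$ and $(go,y)$ has depth at most $L$, there is $\gamma\in\Gamma$ such that $\gamma^{-1}g$ is within $\eta$ of the identity and $\gamma^{-1}y\in Y_\eta$.
\end{lemma}
\begin{proof}
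We may assume that $(g,y)$ lies in a fixed compact set. Since $\Gamma$ is dense in $G$, finitely many $\gamma$ then suffice.
\end{proof}

\section{Chains and patterns}\label{sec:chains}
\subsection{Chains}
A \emph{chain} is a sequence of standard discs in which consecutive discs are orthogonal and all other pairs are disjoint.

\begin{lemma}\label{lem:chain}
Let $D$ and $D'$ be disjoint vertex discs, and let $\alpha$ be an arc from $\partial D$ to $\partial D'$ whose interior misses both. There is a chain from $D$ to $D'$, with an even number of steps, whose intermediate discs lie in any given neighborhood of $\alpha$.
\end{lemma}
\begin{proof}
Let $\A=\Z[1/2]+\Z[1/2]\iota$, a dense subgroup of $\C$. We use two families of standard discs. The \emph{grid} consists of the discs $D_0+t$ for $t\in2\Z+2\Z\iota$, and the discs of squared radius $d_2$ centered at the midpoints of the edges of this lattice. The disc of an edge is orthogonal to the discs of its endpoints, and all other pairs are disjoint. Thus every simple edge path gives a chain.

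The \emph{tail} consists of $D_0$, the disc with center $1+3d/16$ and squared radius $d_3$, and their images under the positive powers of $z\mapsto z/2+2$. It is an infinite chain along the real axis converging to its \emph{tip} $4$. Apart from $D_0$, it lies in the sector $|\arg z|<40^\circ$. For $\gamma\in\PGL(2,R)$, a \emph{$\gamma$-tail} is the image of the tail under a map $z\mapsto\gamma(2^juz+t)$ with $j\in\Z$, $u\in\{\pm1,\pm\iota\}$ and $t\in\A$.

Two disjoint $\gamma$-tails can be joined inside any connected open set containing them. Indeed, in the coordinate given by $\gamma$, join the tips by a simple polygonal path with vertices in $\A$ and directions $\pm1,\pm\iota$, which prolongs each tail and otherwise avoids both. For large $j$, truncate both tails at their discs of radius $2^{-j}\sqrt d$, and follow the path in the grid scaled by $2^{-j}$.

A \emph{bridge} from $\gamma$ to $\gamma'$ is a doubly infinite chain made of a $\gamma$-tail and a $\gamma'$-tail with the same first disc. For an open set $U$, write $\gamma\sim_U\gamma'$ if one can pass from $\gamma$ to $\gamma'$ by finitely many steps of two kinds: right multiplication by a map $z\mapsto2^jz+t$ with $t\in\A$, which does not change the set of tails, and crossing a bridge. We require the bridges to lie in $U$ and to have disjoint closures. Write $\gamma\sim\gamma'$ if this holds for every nonempty $U$. Since $U$ contains two disjoint open sets, $\sim$ is an equivalence relation. It is left invariant, so $\Gamma'=\{\gamma\mid\gamma\sim1\}$ is a group. We claim that $\Gamma\subset\Gamma'$.

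\emph{Two kinds of bridges.} Let $a\in E$. Choose $u\in\{\pm1,\pm\iota\}$ such that $au$ is within $46^\circ$ of $-1$. The tail and its rotation by $au$ form a bridge from $1$ to $z\mapsto az$. Next let $c\in I$ and $j_c(z)=\lambda_c/z$. This map preserves $D_0+c$ and takes the interval $(c,\infty)$ into $(0,c)$. Hence the tail translated by $c$ and its image under $j_c$ form a bridge from $1$ to $j_c$, which avoids $0$ and $\infty$. Scaling by powers of $2$ takes bridges of either kind to bridges between the same two elements. So bridges of the first kind exist arbitrarily close to $0$, and infinitely many disjoint bridges of the second kind exist near each of $0$ and $\infty$. Since $j_cj_{c'}$ is multiplication by $\lambda_c/\lambda_{c'}$, we get $1\sim_U(z\mapsto az)$ for every $a\in\Theta$ and every neighborhood $U$ of $0$.

\emph{Affine maps.} For $a\in\Theta$ and $q\in\A$ let $m_q(z)=a(z-q)+q$. Let $\tau$ be a translation and $t\in\A$. We can pass from $\tau$ to $\tau m_q$ using bridges near $\tau(q)$, and then to $\tau m_qm_{q+t}^{-1}$ using bridges near $\tau(q+at)$. The map $m_qm_{q+t}^{-1}$ is translation by $(a-1)t$. Given $U$, write any $t\in\A$ as a sum of many small elements of $\A$, and repeat this construction, choosing $q$ each time so that all the points used are distinct and lie in $U$. This shows that $\Gamma'$ contains the translations by $(a-1)\A$. Now $az=m_q(z+(1-a^{-1})q)$, where $q$ can be taken in $U$, so $\Gamma'$ contains $z\mapsto az$. Since $R=\Z[1/2][\Theta]$, it contains all translations by $R$.

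\emph{An inversion.} The group generated by $2$ and $\Theta$ is dense in $\C^*$. Given $U$, choose an element $t\in U$ of this group. Let $b_1(z)=z+t$ and $b_2(z)=z-\lambda_1/t$. We pass from $1$ to $f_t=b_1j_1b_2j_1$, using two disjoint bridges near $b_1(0)=t$ and $b_1j_1b_2(\infty)=t$. The steps $b_1,b_2\in\Gamma'$ are carried out elsewhere in $U$. One computes
\begin{equation}
f_t(z)=\frac{t^2}{t-z}=f(1-t^{-1}+t^{-2}z),\qquad\text{where } f(z)=\frac1{1-z}.
\end{equation}
The affine map in this formula lies in $\Gamma'$, so $1\sim_Uf$. Hence $f\in\Gamma'$, and $\Gamma'$ contains all elementary matrices over $R$. These generate $\SL(2,R)$ by Vaserstein's theorem~\cite{Va}. This proves the claim.

Let $U$ be a neighborhood of $\alpha$ with $U\setminus(D\cup D')$ connected. Take a $\gamma$-tail starting with $D$, where $\gamma\in\Gamma$. By Lemma~\ref{lem:discs}(3), a high power of a suitable hyperbolic element preserving $D$ moves all its other discs into a small part of $U$. Do the same for $D'$. By the claim, the two resulting elements of $\Gamma$ are related by disjoint bridges in a small open subset of $U$ away from these tails. Now join the tails in order, each time in the complement of what has been constructed so far. This complement stays connected, since each path joins two different pieces. Discs of type $d_1$ alternate with discs of the other types, so the number of steps is even.
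\end{proof}

\subsection{Patterns}
A \emph{pattern} is a finite set $\Pi$ of standard discs, any two disjoint or orthogonal and no three with a common point, whose union is connected but not simply connected. The components of the complement of the union are its \emph{holes}.

Removing the open half-spaces over the discs from $\Hy$ leaves a right-angled polyhedron $C_\Pi$. Its reflection group maps onto $(\Z/2)^\Pi$. The kernel is torsion free, non-elementary and convex cocompact, and it defines a manifold $N_\Pi$ made of $2^{|\Pi|}$ copies of $C_\Pi$ (see~\cite{Da}). The conformal boundary of $N_\Pi$ is made of copies of the holes. If a hole $J$ is adjacent to $b$ discs, then $2^b$ copies of $J$ form a closed surface with a projective structure depending only on $J$.

An end of a convex cocompact manifold is determined up to isometry by the projective structure on its surface at infinity~\cite{KP}. Let $\V$ be the $\Q$-vector space with basis the oriented isometry classes of ends, and let $\partial N\in\V$ be the sum of the ends of $N$. Let $[J]\in\V$ be $2^{-b}$ times the end determined by $J$. Then
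\begin{equation}\label{eq:pattern}
\partial N_\Pi=2^{|\Pi|}\sum_J[J].
\end{equation}
We let $\LL\subset\V$ be the span of the vectors $\partial N_\Pi$.

\begin{lemma}\label{lem:subdiv}
If $\Pi\subset\Pi'$ are patterns and $J$ is a hole of $\Pi$, then $[J]\equiv\sum[J']$ modulo $\LL$, where the sum is over the holes $J'\subset J$ of $\Pi'$.
\end{lemma}
\begin{proof}
Since no three discs meet, each disc of $\Pi'\setminus\Pi$ meets only one hole of $\Pi$. Adding to $\Pi$ the discs that meet $J$ gives a pattern $\Pi''$. Compare~\eqref{eq:pattern} for $\Pi$ and $\Pi''$.
\end{proof}

\section{Subdividing the ends}\label{sec:subdivide}
Let $\Lambda\subset\Gamma$ be torsion free, non-elementary and convex cocompact.

\begin{definition}
An \emph{$L$-control} for $\Lambda$ consists of a nonempty closed convex $\Lambda$-invariant set $\K\subset\Hy$ with compact quotient, and an equivariant map $y\colon\K\to Y$, such that every $(x,y(x))$ has depth at most $L$ and
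\[
\dist(y(x),y(x'))\leq L(1+\dist(x,x'))\qquad\text{for }x,x'\in\K.
\]
We put $\cost(\K)=\Vol((\K^1\setminus\K)/\Lambda)$.
\end{definition}

Every such set $\K$ is part of an $L$-control for some $L$. The point of the next result is that $\V_0$ does not depend on $\Lambda$ or $L$.

\begin{proposition}\label{prop:convert}
There are a finite dimensional normed subspace $\V_0\subset\LL$ and constants $C_L$ with the following property. For any $\Lambda$ with an $L$-control $(\K,y)$, there are an integer $m\geq1$ and a convex cocompact manifold $N^\sharp$ defined over $F$, whose convex core contains $m$ disjoint copies of $\K/\Lambda$, such that
\begin{equation}
\partial N^\sharp\in\V_0,\qquad\|\partial N^\sharp\|\leq mC_L\cost(\K).
\end{equation}
\end{proposition}

The proof occupies this section. We may assume that the domain of discontinuity $\Omega$ of $\Lambda$ is nonempty. A constant is \emph{uniform} if it depends only on the choices in Section~\ref{sec:prelim}.

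\subsection{A triangulation}
For $v\in\Omega$ let $\pi(v)$ be the point where the horoballs centered at $v$ first touch $\K$. Give $\Omega$ the conformal metric that agrees at $v$ with the visual metric from $\pi(v)$. It is the supremum of the visual metrics from points of $\K$. A \emph{normal chart} at $v$ is a coordinate in which $v=0$ and $\pi(v)=o$. In such a chart $\K$ misses the open unit half-ball. So the unit disc lies in $\Omega$, and the metric near $0$ is $(2+O(|z|))|dz|$.

If $\partial\K$ has principal curvatures $\kappa_i\geq0$, then $\pi^{-1}$ stretches the principal directions by $1+\kappa_i$, and the map to the parallel surface at distance $s$ stretches them by $\cosh s+\kappa_i\sinh s$. Applying this to small neighborhoods of $\K$, we see that $\pi$ is $1$-Lipschitz, and that the area of $\Omega/\Lambda$ is at most a uniform multiple of $\cost(\K)$.

If an element of $\Lambda$ moves $x\in\K$ by at most $1$, it moves $(x,y(x))$ by at most $2L+1$. This point has depth at most $L$, so the element lies in one of finitely many conjugacy classes of $\Gamma$. The nontrivial elements of $\Lambda$ are loxodromic, so the injectivity radius of $\Omega/\Lambda$ is bounded below in terms of $L$. We may now average $y\circ\pi$ using a Lipschitz partition of unity and barycenters in $Y$, which are Lipschitz in the weights~\cite{St}. This gives an equivariant $L'$-Lipschitz map $\tilde y\colon\Omega\to Y$ such that $(\pi(v),\tilde y(v))$ has depth at most $L'$, where $L'$ depends only on $L$.

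Let $r>0$ be small in terms of $L$, and take a maximal $r$-separated set in $\Omega/\Lambda$. Round discs make sense in every chart, so this set has a Delaunay decomposition. Subdividing the cells that are not triangles gives a simplicial triangulation of $\Omega/\Lambda$ with $O(r^{-2}\cost(\K))$ triangles. Lift it to $\Omega$. For each vertex $v$ choose, equivariantly, the element $g_v\in G$ given by $z\mapsto rz/2$ followed by the inverse of a normal chart. In the coordinate given by $g_v$, the triangles near $v$ have sides between $1$ and $2$ and angles at least $30^\circ$, up to errors tending to zero with $r$. Put $x_v=g_vo$.

\subsection{A pattern of bounded complexity}
We first choose, equivariantly, points $y_v\in Y$ such that the depth of $(x_v,y_v)$ is uniformly bounded, as is $\dist(y_v,y_w)$ for adjacent $v$ and $w$.

Let $\delta_v$ be the depth of $(x_v,\tilde y(v))$. If $\delta_v=0$, put $y_v=\tilde y(v)$. Otherwise let $\zeta$ be the line where the depth is attained. In the normal chart at $v$ we have
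\begin{equation}
\log\frac{|\zeta|^2+r^2/4}{(r/2)(1+|\zeta|^2)}=h_\zeta(x_v,\tilde y(v))-h_\zeta(o,\tilde y(v))\leq L'.
\end{equation}
So for small $r$ the point $\zeta$ lies in $\Omega$, close to $v$, and $\dist(\tilde y(v),\tilde y(\zeta))\leq1$. As $\Lambda$ acts freely on $\Omega$, we can choose equivariantly an escape ray from $\tilde y(\zeta)$ for each $\zeta\in\Omega\cap\PP(F)$. Let $y_v$ be the point with parameter $\delta_v$ on this ray.

Then $|h_\zeta(x_v,y_v)|$ is uniformly bounded, and so is the depth, by~\eqref{eq:had}. For adjacent vertices, $(x_v,\tilde y(v))$ and $(x_w,\tilde y(w))$ are at uniformly bounded distance. If their depths are attained at the same line, then $y_v$ and $y_w$ lie on the same ray and $|\delta_v-\delta_w|$ is uniformly bounded. If not, both depths are uniformly bounded by~\eqref{eq:had}. In either case $\dist(y_v,y_w)$ is uniformly bounded.

Apply Lemma~\ref{lem:frame} to $(g_v,y_v)$, with a small uniform $\eta$, to get elements $\gamma_v\in\Gamma$, chosen equivariantly. For adjacent vertices, $\gamma_v^{-1}\gamma_w$ moves the base point of $\Hy\times Y$ a uniformly bounded distance. These elements therefore lie in a \emph{uniform finite set}. Let $D=D_0/16$, which is a vertex disc. For each element $f$ that can occur, fix once and for all a chain from $D$ to $fD$ whose intermediate discs lie within $10^{-3}$ of the part of the segment $[0,f(0)]$ between these two discs. This is possible by Lemma~\ref{lem:chain}.

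Orient the edges equivariantly. Place the disc $\gamma_vD$ at each vertex $v$, and along each edge $vw$ place the image under $\gamma_v$ of the chain for $\gamma_v^{-1}\gamma_w$. If $\eta$ and $r$ are small, the bounds on sides and angles show that different chains meet only in common vertex discs. We obtain a $\Lambda$-invariant family of discs in $\Omega$ with one hole $J_\tau$ for each triangle $\tau$. Up to the action of $\Gamma$, these holes belong to a uniform finite list. Let $\V_0$ be the intersection of $\LL$ with the span of their classes, with any norm.

Remove the open half-spaces over all these discs from $\Hy$. This leaves a right-angled polyhedron $C$ containing $\K$ in its interior. Let $W$ be its reflection group and $b$ the number of $\Lambda$-orbits of discs. Map $W\rtimes\Lambda$ to $(\Z/2)^b$ by killing $\Lambda$ and sending each reflection to the generator for its orbit. The kernel defines a convex cocompact manifold $N^\sharp$ over $F$, made of $m=2^b$ copies of $C/\Lambda$. The discs around a hole lie in distinct orbits, so
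\begin{equation}
\partial N^\sharp=m\sum_\tau[J_\tau],
\end{equation}
where $\tau$ runs over the triangles of $\Omega/\Lambda$.

The limit set of $W\rtimes\Lambda$ contains that of $\Lambda$ and meets every one of the discs, so it is $O(r)$-dense in $\Omega$. It therefore meets every visual hemisphere seen from a point of $\K$, and its convex hull contains $\K$. The following lemma completes the proof of Proposition~\ref{prop:convert}.

\subsection{The sum of the holes}
\begin{lemma}
We have $\sum_\tau[J_\tau]\in\LL$.
\end{lemma}
\begin{proof}
Extend the triangulation of $\Omega/\Lambda$ to a simplicial triangulation of the compact manifold $(\Hy\cup\Omega)/\Lambda$, and lift it to $\Hy\cup\Omega$. We will assign, equivariantly, a vertex disc to each vertex and a chain to each edge. The simplices in the star of an edge lie in distinct orbits, so choosing one orbit at a time we face only finitely many conditions at each step.

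Keep the discs at the boundary vertices. For each boundary edge, choose a smooth arc joining its two discs and running alongside the old chain, disjoint from it. Give each interior vertex a tiny vertex disc, and each interior edge a smooth arc in $\PP(\C)$ joining its two discs. By general position we can arrange the following for every edge $e$. The vertex discs in the star of $e$ are disjoint, and the interior of the arc of $e$ misses them. The arcs of the other edges in the star cross the arc of $e$ transversely, at distinct interior points.

Put a tiny vertex disc at each crossing of two arcs that belong to a common tetrahedron. Then use Lemma~\ref{lem:chain} to replace the remaining pieces of arcs by very thin chains. For each triangle or tetrahedron $\sigma$, the discs on the edges of $\sigma$ now form a pattern $\Pi_\sigma$.

The boundary of an oriented triangle $\tau$ gives a closed curve in the union of the discs of $\Pi_\tau$. Its winding number $w_\tau$ is a function on the holes, defined up to a constant. By~\eqref{eq:pattern}, the element
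\begin{equation}
\kappa(\tau)=\sum_Jw_\tau(J)[J]\in\V/\LL
\end{equation}
is well defined. It is $\Lambda$-invariant and changes sign with the orientation of $\tau$. If $\tau$ is a face of a tetrahedron $T$, Lemma~\ref{lem:subdiv} lets us compute $\kappa(\tau)$ from the holes of $\Pi_T$. The winding numbers of the four faces of $T$ add up to a constant, so $\kappa(\partial T)=0$. Summing over the tetrahedra of the quotient shows that the sum of $\kappa(\tau)$ over the boundary triangles is zero.

For a boundary triangle, $\kappa(\tau)$ is the class of the hole $J'_\tau$ enclosed by its three new chains. For each boundary edge $e$ there is a hole $B_e$ between the old and the new chain. By Lemma~\ref{lem:subdiv}, $[J_\tau]-[J'_\tau]$ is congruent to the sum of $\pm[B_e]$ over the sides of $\tau$, with the plus sign when the new chain lies in $J_\tau$. Each $B_e$ occurs once with each sign. Hence $\sum[J_\tau]\equiv\sum[J'_\tau]\equiv0$.
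\end{proof}

\section{Manifolds with small boundary}\label{sec:small}
\begin{proposition}\label{prop:small}
For every pattern $\Pi$ there is an $L$ with the following property. For every $\varepsilon>0$ there is a torsion free convex cocompact group $\Lambda\subset\Gamma$ with an $L$-control $(\K,y)$, such that $\K/\Lambda$ contains $k\geq1$ disjoint copies of the body of $N_\Pi$ and $\cost(\K)\leq\varepsilon k$.
\end{proposition}

We take a free group whose convex core is large compared with its boundary, fill the core with copies of the walls of $C_\Pi$, and reflect in them.

\subsection{Two geometric lemmas}
We fix a universal constant $c_0$ such that the convex hull of any set lies within $c_0$ of the union of the geodesic segments joining its points.

\begin{lemma}\label{lem:template}
For all $t,\varepsilon>0$ there is a Schottky group $\Phi$ of rank two, with convex hull $\HH$, such that $\Vol((\HH^t\setminus\HH)/\Phi)\leq\varepsilon\Vol(\HH/\Phi)$.
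\end{lemma}
\begin{proof}
The fiber group of the figure-eight knot complement is free of rank two and has limit set $\PP(\C)$. By the density theorem~\cite{NS,Oh} it is an algebraic limit of Schottky groups $\Phi_j$. Fixed points of loxodromic elements persist, so the hulls $\HH_j$ contain balls around $o$ whose radii tend to infinity. The generators move $o$ a bounded distance, so $o$ stays at bounded distance from the thick part of $\Hy/\Phi_j$. The thick part is connected and unbounded. It follows that $\Vol(\HH_j/\Phi_j)\to\infty$.

An essential simple loop on $\partial\HH_j$ separates the limit set, so its convex hull meets the Cayley graph of $\Phi_j$ drawn through the orbit of $o$. This graph is far from $\partial\HH_j$, so such loops are long. Bridgeman and Canary~\cite{BC} bound the length $\ell_j$ of the bending lamination in terms of the Euler characteristic and a lower bound for the injectivity radius of $\partial\HH_j$. Thus $\ell_j$ is bounded. The surface at distance $s$ from the core has area $4\pi\cosh^2s+\ell_j\sinh s\cosh s$, and the result follows.
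\end{proof}

\begin{lemma}\label{lem:billiard}
For $0<\theta<1$ there is $t_1\geq2$ with the following property. Let $C$ be a polyhedron whose bounding planes are pairwise orthogonal or at distance at least $\theta$, and let $W$ be its reflection group. If a closed convex set $\K$ meets $C$ and all its bounding planes, then the convex hull of $W(C\cap\K)$ lies in $W(C\cap\K^{t_1})$.
\end{lemma}
\begin{proof}
The folding map $\Hy\to C$ is $1$-Lipschitz. It takes a geodesic joining two points of $W(C\cap\K)$ to a billiard path $p(s)$ with endpoints in $\K$. By the choice of $c_0$, it is enough to bound the maximum $M$ of $\sinh\dist(p(s),\K)$. Suppose that $M\geq2$ and that it is attained at $s=0$.

Work in the hyperboloid model. Let $\nu$ be the outward unit normal to the supporting plane at the point of $\K$ nearest $p(0)$, and put $u(s)=\langle p(s),\nu\rangle$ and $a=\theta/3$. On $[-a,a]$ we have $M/2\leq u\leq M=u(0)$, and $u''=u$ between bounces. The walls hit in this interval are pairwise orthogonal, so there are at most three bounces. Such a wall meets $\K$, so it meets the supporting plane, and its unit normal $v$ has $|\langle v,\nu\rangle|\leq1$. Hence $u'$ jumps by at most $2$ at each bounce. Thus
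\begin{equation}
0\geq u(a)+u(-a)-2u(0)\geq a^2M/2-6a,
\end{equation}
and $M\leq36/\theta$.
\end{proof}

\subsection{An invariant family of planes}
Let $P$ be the intersection of $C_\Pi$ with the $1$-neighborhood of the convex hull of its reflection group. It is compact and meets every wall, and the body of $N_\Pi$ consists of $2^{|\Pi|}$ copies of $P$. Represent the walls by Hermitian matrices $v_i$ with entries in $R$, and let $\langle\,,\rangle$ be the Lorentzian form obtained by polarizing $-\det$. We identify $v_i$ with its plane.

For a relatively compact open neighborhood $\OO$ of the identity in $H$, and $h\in H$, let $\Gamma_h$ be the set of elements of $\Gamma$ whose image in $H$ lies in $h\OO$. For $\gamma\in\Gamma_h$, we call $\gamma P$ a \emph{copy}, and $\gamma v_i$ a \emph{plane of color $i$}.

\begin{lemma}\label{lem:planes}
There are $\OO$ and $0<\theta<1$ such that the following hold for every $h$.
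\begin{enumerate}
\item Two planes either coincide and have the same color, or are orthogonal and have different colors, or are at distance at least $\theta$.
\item The copies are disjoint, and $\gamma P$ meets no plane other than the $\gamma v_i$.
\item If $x$ lies on a plane, then the reflection in that plane moves $hy_0$ a bounded distance, and $(x,hy_0)$ has bounded depth. The bounds depend only on $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
A nonzero element of $R$ that is small in $F'$ is large in $\C$. For $\gamma,\gamma'\in\Gamma_h$, the element $\delta=\gamma^{-1}\gamma'$ is close to the identity in $H$. So if $\OO$ is small, $\langle v_i,\delta v_j\rangle$ is either very large or equal to $\langle v_i,v_j\rangle$. In the first case the planes are far apart. In the second case, with $i\neq j$, they are in the same relative position as $v_i$ and $v_j$. In the second case with $i=j$, the matrix $\delta v_i-v_i$ is isotropic and orthogonal to $v_i$. If it were nonzero, it would give a point of $\PP(F)$ on the circle of $v_i$, contradicting Lemma~\ref{lem:discs}(1). This proves (1).

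If $\delta P$ meets $P$, then $\delta$ is bounded in $G$, so $\delta=1$. If $\delta v_j$ meets $P$, then $\delta v_j-v_j$ is bounded in $\C$ and small in $F'$, so it is zero. This proves (2).

The reflection $r$ in $\gamma v_i$ moves $hy_0$ a bounded distance, because $\gamma^{-1}h\in\OO^{-1}$. It fixes $x$, so $h_{r\zeta}(x,hy_0)-h_\zeta(x,hy_0)$ is bounded. By Lemma~\ref{lem:discs}(1) we have $r\zeta\neq\zeta$ for all $\zeta\in\PP(F)$, and (3) follows from~\eqref{eq:had}.
\end{proof}

We also define a map $y_h\colon\Hy\to Y$. For each end of the tree used for escape rays, choose measurably an escape ray from $y_0$. Translating by $h$ gives an escape ray from $hy_0$ for every $\zeta\in\PP(F)$. If $(x,hy_0)$ has depth $\delta>0$, attained at $\zeta$, let $y_h(x)$ be the point with parameter $\delta$ on that ray. Otherwise let $y_h(x)=hy_0$. By~\eqref{eq:had}, the point $(x,y_h(x))$ has depth zero, and $y_h$ is coarsely Lipschitz with a uniform constant. By Lemma~\ref{lem:planes}(3), if $x$ lies on a plane then the reflection in that plane moves $y_h(x)$ a bounded distance. Replacing $h$ by $\gamma h$ translates the copies, the planes and the map $y_h$ by $\gamma$.

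\subsection{Making the family periodic}
Let $\Phi=\langle s_1,s_2\rangle$ be a Schottky group with $o$ in its hull $\HH$. Suppose that elements $\gamma_\varphi\in G$, for $\varphi\in\Phi$, are such that $\gamma_\varphi^{-1}\gamma_{\varphi s_i}$ is always close to $s_i$. We use the following standard consequences of the stability of quasi-geodesics (compare~\cite[Thm.~1.3]{Bo}). The map $\varphi\mapsto\gamma_\varphi o$ is a quasi-isometric embedding, with constants depending only on $\Phi$. Let $\HH_1$ be the convex hull of its image. Given $\varrho$, if the approximation is close enough, then inside each ball $B(\gamma_\varphi o,\varrho)$ the sets $\HH_1$ and $\gamma_\varphi\HH$ lie within $c_0+1$ of each other. The reason is that a geodesic between orbit points which crosses this ball is close there to one whose endpoints are at bounded word distance from $\varphi$.

Choose $a$ with $P\subset B(o,a)$, and put $t=2c_0+a+t_1+4$, where $t_1$ is given by Lemma~\ref{lem:billiard}. Let $\varepsilon'>0$. By Lemma~\ref{lem:template} we can choose $\Phi$ and compact sets $A\subset\HH$ and $B\subset\Hy$ such that
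\begin{itemize}
\item the $\Phi$-translates of $A$ are pairwise disjoint,
\item the translates of the interior of $B$ cover the closure of $\HH^t\setminus\HH$,
\item $0<\Vol(B)\leq\varepsilon'\Vol(A)$.
\end{itemize}
Next choose $\varrho$ so large that $A^a\subset B(o,\varrho/2)$ and that, for all close approximations, the balls $B(\gamma_\varphi o,\varrho/2)$ cover $\HH_1^t$. Choose $\ell$ such that two balls $B(\gamma_\varphi o,\varrho)$ can meet only if their indices are at word distance at most $\ell$. Finally let $\eta$ be sufficiently small.

The group $\Phi$ acts on $\Gamma\backslash(G\times H)$ by right multiplication on $G$, preserving the Haar probability measure. By Lemma~\ref{lem:frame}, applied to $(g,y_h(go))$, there is a measurable equivariant choice of $\gamma=\gamma(g,h)\in\Gamma$ with $\gamma^{-1}g$ within $\eta$ of the identity and $\gamma^{-1}y_h(go)\in Y_\eta$. Give the point $\Gamma(g,h)$ a \emph{label} consisting of
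\begin{itemize}
\item the elements $c_i=\gamma^{-1}\gamma(gs_i,h)$ of $\Gamma$, which are close to $s_i$;
\item the colored planes and the copies meeting $B(\gamma o,\varrho)$, translated by $\gamma^{-1}$;
\item the map $\gamma^{-1}y_h\gamma$ on $B(o,\varrho)$, up to an error of $1$;
\item the number of $\gamma'\in\Gamma_h$ with $\gamma'o\in gA$.
\end{itemize}
Finitely many labels suffice. For the first and third entries this holds because $y_h$ is uniformly coarsely Lipschitz and $\Gamma$ acts properly. If a plane or copy meets the ball, then $\gamma^{-1}h$ lies in a fixed compact set by Lemma~\ref{lem:planes}(3), and the discreteness of $R$ gives finiteness for the other entries. By unfolding, the mean of the last entry is $\nu\Vol(A)$, where $\nu>0$ depends only on $\OO$.

We now use Bowen's argument~\cite[Sec.~2]{Bo}. The \emph{type} of a point $z$ is the list of labels of the points $z\varphi$ with $|\varphi|\leq\ell$. Let $\mu_\alpha$ be the measure of the set of points of type $\alpha$, and $\mu^i_{\alpha\beta}$ the measure of those for which $zs_i$ has type $\beta$. Then
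\begin{equation}
\sum_\beta\mu^i_{\alpha\beta}=\mu_\alpha=\sum_\beta\mu^i_{\beta\alpha}.
\end{equation}
These equations have a nearby rational solution with the same support. After clearing denominators, it defines a finite labeled set with two permutations, that is, with an action of $\Phi$. The labels within word distance $\ell$ of any of its elements agree with the type of some point $z$. Choose an orbit $U=u_0\Phi$ on which the mean of the last entry is at least $\nu\Vol(A)/2$.

Define $\gamma_1=1$ and $\gamma_{\varphi s_i}=\gamma_\varphi c_i(u_0\varphi)$. The map $\varphi\mapsto\gamma_\varphi$ restricts to an isomorphism from the stabilizer of $u_0$ to a convex cocompact group $\Lambda_1\subset\Gamma$. Put $\K_1=\HH_1^{c_0+a+2}$. Use $\gamma_\varphi$ to transport the label of $u_0\varphi$ to the ball $B(\gamma_\varphi o,\varrho)$. Keep the planes that meet $\K_1$ in this ball, and the copies that lie in $\K_1$. The data on any one ball and on all balls meeting it are a translate of the data of a single pair $(g,h)$. This has the following consequences.

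\emph{The planes and copies satisfy parts (1) and (2) of Lemma~\ref{lem:planes}.} A plane meets $\K_1^{t_1}$ in a convex set. Passing from ball to ball along this set shows that the plane is recorded, with its color, in every ball that meets the set. If two planes come within $\theta$ of each other near a point $p$, then both pass within distance $2$ of the point of $\K_1$ nearest $p$, because both meet $\K_1$. So they are recorded in the same label, and (1) holds. Part (2) is local.

\emph{There is an equivariant map $y\colon\K_1^{t_1}\to Y$ with the same properties as $y_h$.} For each element of $U$ choose a pair $(g,h)$ realizing its type. For each $x$ choose, equivariantly, a ball containing it, and use the corresponding translate of $y_h$. Different choices differ by a bounded amount. So $(x,y(x))$ has depth zero, $y$ is coarsely Lipschitz, and for $x$ on a plane the reflection in that plane moves $y(x)$ a bounded distance. All the bounds depend only on $\Pi$.

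\emph{There are at least $|U|\nu\Vol(A)/2$ orbits of copies.} The copies counted at $\varphi$ are centered very close to $\gamma_\varphi A$. They therefore lie in $\K_1$, and different $\varphi$ give different copies.

\emph{The volume of $(\K_1^{t_1+1}\setminus\K_1)/\Lambda_1$ is at most $|U|\Vol(B)$.} Near $\gamma_\varphi o$ this shell lies in $\gamma_\varphi(\HH^t\setminus\HH)$, so it is covered by the sets $\gamma_\varphi B$.

\subsection{Proof of Proposition~\ref{prop:small}}
The planes cut $\Hy$ into right-angled chambers, and each copy lies in one of them. By the last two statements there is a chamber $C$, with stabilizer $\Lambda_C\subset\Lambda_1$, which contains $k\geq1$ orbits of copies and satisfies
\begin{equation}\label{eq:chamber}
\Vol\big((C\cap\K_1^{t_1+1}\setminus\K_1)/\Lambda_C\big)\leq2\varepsilon'k/\nu.
\end{equation}
Let $W$ be the reflection group of $C$. Map $W\rtimes\Lambda_C$ onto $(\Z/2)^\Pi$ by killing $\Lambda_C$ and using the colors, and let $\Lambda$ be the kernel. It is torsion free by Lemma~\ref{lem:planes}(1), and it lies in $\Gamma$ by Lemma~\ref{lem:discs}(2).

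Let $\K$ be the closed convex hull of $W(C\cap\K_1)$. By Lemma~\ref{lem:billiard} it lies in $W(C\cap\K_1^{t_1})$, so $\K/\Lambda$ is compact. The manifold $\Hy/\Lambda$ consists of $2^{|\Pi|}$ copies of $C/\Lambda_C$. The preimage of each copy of $P$ is a copy of the body of $N_\Pi$ in $\K/\Lambda$, and these $k$ bodies are disjoint. The folding map takes $\K^1\setminus\K$ into $C\cap\K_1^{t_1+1}\setminus\K_1$, so~\eqref{eq:chamber} gives $\cost(\K)\leq2^{|\Pi|+1}\varepsilon'k/\nu$.

Define $y(wx)=wy(x)$ for $w\in W$ and $x\in C\cap\K_1^{t_1}$, making an equivariant choice on the walls. The depth is still zero. A geodesic of length less than $\theta$ crosses at most three walls, and each crossing changes $y$ by a bounded amount. So $(\K,y)$ is an $L$-control with $L$ depending only on $\Pi$. Taking $\varepsilon'$ small completes the proof.\qed

\section{Proof of Proposition~\ref{prop:close}}
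Since $\V_0$ is a finite dimensional subspace of $\LL$, there are patterns $\Pi_1,\dots,\Pi_l$ such that the vectors $e_j=\partial N_{\Pi_j}$ are linearly independent and their span contains $\V_0$. Choose $C$ such that the coordinates of any $v\in\V_0$ with respect to the $e_j$ are at most $C\|v\|$ in absolute value.

Apply Proposition~\ref{prop:small} to $\Pi_j$, and then Proposition~\ref{prop:convert}. As $L$ does not depend on $\varepsilon$, we get a manifold $Q_j$ over $F$ whose convex core contains $k_j\geq1$ disjoint copies of the body of $N_{\Pi_j}$, with $\partial Q_j\in\V_0$ and
\begin{equation}
\|\partial Q_j\|\leq\frac{k_j}{2lC}.
\end{equation}
Taking disjoint unions of copies of the $Q_j$, we may assume that all $k_j$ equal the same arbitrarily large integer $k$. Also apply Proposition~\ref{prop:convert} to $\Lambda_0$, with $\K$ the $1$-neighborhood of its convex hull. This gives a manifold $Q_0$ whose convex core contains the body of $\Hy/\Lambda_0$.

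Let $Q$ be the disjoint union of $Q_0,\dots,Q_l$. For large $k$ we have
\begin{equation}
\partial Q=\sum_ja_je_j,\qquad|a_j|\leq k/2+C\|\partial Q_0\|\leq k.
\end{equation}
Replacing $Q$ by several copies of itself, we may assume that the $a_j$ are integers.

Start with the body of $Q$. If $a_j>0$, remove the interiors of $a_j$ of the copies of the body of $N_{\Pi_j}$ lying in $Q_j$. If $a_j<0$, add $|a_j|$ separate copies of this body. The result is a compact hyperbolic manifold with convex boundary components, where an end has been cut off, and concave ones, where a body has been removed. Each isometry class of ends occurs equally often among the two kinds. Gluing them in pairs gives a closed hyperbolic manifold that contains the body of $\Hy/\Lambda_0$.

All the pieces are defined over $F$. A gluing map conjugates one non-elementary subgroup of $\PGL(2,F)$ to another. These subgroups are Zariski dense, so the gluing map lies in $\PGL(2,F)$. Hence the closed manifold is defined over $F$.\qed

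\section{Realizing homology classes}
\subsection{Proof of Proposition~\ref{prop:realize}}
We replace each tetrahedron of a $3$-cycle by a small deformation of one fixed convex cocompact manifold.

\subsubsection{The model}
Apply Sections~\ref{sec:prelim} and~\ref{sec:chains} with $\Lambda_0$ trivial. Choose a pattern $\Pi$ consisting of four vertex discs joined by six chains, each with an even number of steps, as in the $1$-skeleton of a tetrahedron $\sigma$. Let $V$ be a regular neighborhood of this $1$-skeleton in $\sigma$. We identify $C_\Pi$, compactified by its four holes, with the closure $\Delta$ of $\sigma\setminus V$. The holes correspond to the faces of $\sigma$. The walls divide $\Delta\cap V$ into \emph{tiles}: one for each vertex, and a row of rectangles along each edge.

Assign to each tile $f$ one of the two generators $e(f)$ of $(\Z/2)^2$, so that adjacent tiles get different generators. Glue four copies $\Delta\times\{u\}$, $u\in(\Z/2)^2$, by identifying the copies $u$ and $u+e(f)$ along $f$. The result $X$ is a convex cocompact manifold together with its conformal boundary. It has four boundary components, and they are quasi-Fuchsian, since the discs around each hole form a cycle without chords.

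Let $c_f\in\PGL(2,F)$ be complex conjugation followed by the reflection in $f$. Develop the even copies of $\Delta$ by the inclusion and the odd copies by complex conjugation. The flat bundle of $X$ is then trivial on each copy and is glued along $f$ by $c_f$. For adjacent tiles, $c_fc_{f'}^{-1}$ is an involution.

\subsubsection{A flat bundle}
Represent $\xi$ by a closed $3$-manifold $Z$ with a flat $\SL(2,F)$-bundle $\mathcal E$. The associated $\SL(2,\C)$-bundle has a continuous section, since $\SL(2,\C)$ is $2$-connected. Take a fine triangulation and pass to its barycentric subdivision. Approximating the section, we get a point $t_v$ in the fiber of $\mathcal E$ over each vertex, such that $t_w=t_vg_{vw}$ along each edge, with $g_{vw}\in\SL(2,F)$ as close to the identity as we like. From now on we regard $\mathcal E$ as a $\PGL(2,F)$-bundle.

The barycentric subdivision gives a map $Z\to\sigma$ that is an isomorphism on each tetrahedron. Call a tetrahedron positive or negative according to the degree of this map. Adjacent tetrahedra have opposite signs. The preimage $V_Z$ of $V$ is a handlebody. Its boundary is tiled by a punctured sphere for each vertex and a row of annuli along each edge. We write $c_f$ and $e(f)$ for the data of the corresponding model tile.

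We choose a flat section $A_f$ of $\mathcal E$ over each tile. For the tile of a vertex $v$ put $A_f=t_vc_f$. Let $f_0,\dots,f_b$ be the tiles along an edge $vw$, including those of $v$ and $w$. Put $A_{f_j}=t_vc'_j$, where $c'_0=c_{f_0}$ and $c'_j=g_{vw}c_{f_j}$ for $j\geq2$. We claim that there is $c'_1\in\PGL(2,F)$ close to $c_{f_1}$ such that $c'_0c_1'^{-1}$ and $c'_1c_2'^{-1}$ are both involutions.

Indeed, involutions are represented by invertible matrices of trace zero. The element $g=c'_0c_2'^{-1}$ is close to the product $u_1u_2$ of two distinct involutions given by the model. The conditions $\tr u=\tr(gu)=0$ are independent and linear over $F$, so they have a solution $u$ over $F$ close to $u_2$. Then $c'_1=uc'_2$ has the required properties. Thus $A_f$ and $A_{f'}$ differ by an involution for all adjacent tiles.

Take four copies $Z\times\{u\}$ of $Z$, and identify the copies $u$ and $u+e(f)$ along each tile $f$ of $\partial V_Z$. Put $\mathcal E$ on the even copies and the trivial bundle on the odd copies, and glue them over $f$ using $A_f$. The holonomy around a circle between two tiles is the square of an involution. We therefore get a flat bundle on the whole space.

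Orient the even copies as $Z$ and the odd copies as $-Z$. Their sum represents $2\xi$, since the trivial bundle contributes zero. This cycle is also the sum of two closed manifolds: $Z''$, made of the copies of $V_Z$, and $Z'$, made of the copies of its complement. Cut $V_Z$ along a meridian disc on each side of each circle between tiles. The preimage in $Z''$ of each such disc consists of two spheres, and the preimage of each remaining piece consists of punctured $3$-spheres. So the components of $Z''$ have free fundamental groups, and $Z''$ represents zero. Hence $Z'$ represents $2\xi$.

\subsubsection{The two manifolds}
The manifold $Z'$ is the union of one copy $X_T$ of $X$ for each tetrahedron $T$. Trivialize $\mathcal E$ over $T$ using one of its vertices. The gluing maps of $X_T$ are then close to the $c_f$, so its holonomy is a small deformation of that of $X$. By Marden's stability theorem~\cite{Ma}, it is the holonomy of a convex cocompact manifold $N_T$ whose conformal compactification is $X$. This manifold is defined over $F$.

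If $T$ and $T'$ share a face, then $X_T$ and $X_{T'}$ share a boundary component. It is the same boundary component of $X$ for both, and it has the same quasi-Fuchsian holonomy. The corresponding ends of $N_T$ and $N_{T'}$ are therefore isometric, compatibly with the flat bundles. Let $N^+$ and $N^-$ be the unions of the $N_T$ over the positive and the negative tetrahedra. Their ends are matched in pairs, and $N^+\cup-N^-=Z'$.\qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:field}}
Suppose that $N^+$ and $N^-$ have isometric quasi-Fuchsian ends and are defined over a stable field $F$, and that the holonomy of $N^-$ lies in $\PSL(2,F)$. Apply Proposition~\ref{prop:close} to each component of $N^-$. This embeds its body in a closed hyperbolic manifold $M^-$ defined over $F$. Remove this body and glue in the body of $N^+$. The result is a closed hyperbolic manifold $M^+$, again defined over $F$. The common part cancels, so
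\begin{equation}\label{eq:swap}
[M^+]-[M^-]=[N^+\cup-N^-].
\end{equation}

The group $H_3(\PSL(2,\Qb))$ is an extension of the divisible group $\B(\Qb)$ by $\Q/\Z$ (see~\cite{DS}), so it is divisible. By the Hochschild--Serre spectral sequence, the cokernel of the map from $H_3(\SL(2,\Qb))$ has finite exponent, so it is zero. Hence every class in $H_3(\PSL(2,\Qb))$ is the image of $2\xi$, where $\xi\in H_3(\SL(2,F))$ for some stable number field $F$. Take $N^\pm$ from Proposition~\ref{prop:realize}, and enlarge $F$ to a stable field for which their holonomies lie in $\PSL(2,F)$. Theorem~\ref{thm:main} now follows from~\eqref{eq:swap}.

For Theorem~\ref{thm:field} we cannot enlarge $F$. The map $H_3(\SL(2,F))\to K_3^{\mathrm{ind}}(F)$ is surjective~\cite{HT}, and so is the map from $K_3^{\mathrm{ind}}(F)$ to Suslin's Bloch group~\cite{Su}, which contains $2\B(F)$. So $2\beta$ is, up to torsion, the image of some $\xi\in H_3(\SL(2,F))$. Take $N^\pm$ from Proposition~\ref{prop:realize}. The determinant of the holonomy of $N^+\cup-N^-$ takes values in a finite subgroup of $F^*/F^{*2}$. The associated cover has degree a power of $2$, and it splits into covers of $N^+$ and $N^-$ with isometric ends and holonomy in $\PSL(2,F)$. Applying~\eqref{eq:swap} to these covers proves the theorem.\qed

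\subsection{Proof of Theorem~\ref{thm:volume}}
By the main results of~\cite{GTZ}, for a sufficiently fine triangulation $\rho$ comes from a point $c$ of a Ptolemy variety, which is defined over $\Q$. This point determines an element $\lambda(c)=\sum\pm(u_j,v_j)$ of the extended Bloch group, whose Rogers dilogarithm is $i\Vol_\C(\rho)$. Up to multiples of $\pi i$, the $u_j$ and $v_j$ are integral combinations of logarithms of the coordinates of $c$.

The differential of this dilogarithm is a multiple of $\sum\pm(u_j\,dv_j-v_j\,du_j)$. It vanishes along the Ptolemy variety, by the same cancellation over the faces which shows that $\sum\pm u_j\wedge v_j=0$. So the complex volume is constant on connected components, and we may assume that $c$ has algebraic coordinates. The image of $\lambda(c)$ in $\B(\C)$ then comes from $\B(\Qb)$. By Theorem~\ref{thm:main} it equals $\beta(M^+)-\beta(M^-)$ for closed hyperbolic manifolds $M^\pm$. Modulo $i\pi^2\Q$, the complex volume depends only on the image in $\B(\C)$. This proves the theorem.\qed

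\end{document}
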